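\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The depth of centerflats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rado's centerpoint theorem says that every probability measure on $\R^d$ has a point of depth $\frac1{d+1}$. Bukh, Matou\v{s}ek, and Nivasch conjectured that there is always a $k$-flat of depth $\frac{k+1}{d+k+1}$, and proved this in codimension two. We show that their conjecture fails in every codimension from $3$ to $cd$, and we find what replaces it: the best depth that can be guaranteed in codimension $m\ge3$ is $\frac12-\sqrt m\,d^{-m/(2m-2)+o(1)}$. We also show that the conjectured value is correct up to a logarithmic factor for every $k$. In fixed codimension the deep flats come from the Borsuk--Ulam theorem.
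\end{abstract}

\maketitle

\section{Introduction}

Among the best known consequences of Helly's theorem is the centerpoint theorem of Rado \cite{Rado}:

\begin{quote}
{\em For every probability measure on $\R^d$ there is a point of depth at least $\frac{1}{d+1}$.}
\end{quote}

The {\em depth} of a point, or more generally of a flat, is the infimum of the measures of the closed halfspaces containing it. A flat has depth at least $\rho$ precisely when it is a transversal to the family of all compact convex sets of measure greater than $1-\rho$. For $0\le k<d$, let $\rho(d,k)$ be the supremum of the numbers $\rho$ such that every probability measure on $\R^d$ has a $k$-flat of depth at least $\rho$.

\medskip

Necessary and sufficient conditions for the existence of flat transversals are now known in great generality. The Goodman--Pollack--Wenger theorem for hyperplanes was given a colorful form by Holmsen \cite{Hol}, and these results were extended to $k$-flats by McGinnis and Sadovek \cite{MS} and by Sadovek \cite{Sad}. When applied to measures they yield the central transversal theorem, where the depth is $\frac1{d-k+1}$. For a single measure this is no more than Rado's theorem gives in an arbitrary projection, and the question is how much is gained by choosing the projection well. The {\em centerflat conjecture} of Bukh, Matou\v{s}ek, and Nivasch \cite{BMN} predicts that
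\[\rho(d,k)\ge\frac{k+1}{d+k+1}.\tag{$\ast$}\]
This holds for $k=0$ and $k=d-1$, and it was proved for $k=d-2$ in \cite{BMN}. Bukh and Nivasch \cite{BN} showed that it would be best possible for $k=1$. For $1\le k\le d-2$, Magazinov and P\'or \cite{MP} improved the bound $\frac1{d-k+1}$ by the additive term $\frac1{3(d-k+1)^3}$, and it follows from Klartag's theorem on nearly radial marginals \cite{Kla} that $\rho(d,d-m)\to\frac12$ for fixed $m$. See \cite[Section 4.2]{BS} for further discussion.

In this paper we disprove $(\ast)$, already in codimension three, and determine the exponent with which $\rho(d,d-m)$ approaches $\frac12$.

\subsubsection*{Notation and terminology}
All measures are Borel probability measures. The letters $c$ and $C$ denote positive constants which may change from line to line. We write $|\cdot|$ for the Euclidean norm of a vector or a matrix, $\|\cdot\|$ for the operator norm, and $\hat a=a/|a|$. A {\em Gaussian} vector or matrix has independent standard normal entries, and $Z$ is a standard normal variable.

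We use the following standard facts, for which we refer to \cite{Ver}. A subset of the unit ball of a $D$-dimensional normed space has a $\delta$-net of size at most $(3/\delta)^D$, for $\delta\le1$. A Gaussian $N\times d$ matrix with $d\le N$ has expected operator norm at most $2\sqrt N$, and this norm exceeds $3\sqrt N$ with probability at most $e^{-N/2}$. We also use Gaussian concentration for Lipschitz functions and Dudley's inequality. For the topology, see \cite{MatBU}.

\subsubsection*{Main results}
It is convenient to work with the codimension $m=d-k$ and the {\em defect}
\[\Delta(d,m)=\tfrac12-\rho(d,d-m).\]
The defect is nondecreasing in $m$, since enlarging a flat cannot decrease its depth. Conjecture $(\ast)$ says that $\Delta(d,m)\le\frac{m-1}{2(2d-m+1)}$, which is less than $\frac m{2d}$.

\begin{theorem}\label{t:fixed}
For every fixed $m\ge3$ we have
\[\Delta(d,m)=d^{-\frac{m}{2m-2}+o(1)}\qquad\text{as }d\to\infty.\]
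\end{theorem}

\begin{theorem}\label{t:large}
For all $1\le m\le d$ we have $\Delta(d,m)\le C\sqrt{m/d}$, with an absolute constant $C$. Conversely, for every $\alpha>0$ there is a $c_\alpha>0$ such that $\Delta(d,m)\ge c_\alpha\sqrt{m/d}$ whenever $d^\alpha\le m\le d$ and $d$ is sufficiently large.
\end{theorem}

\begin{corollary*}
There is an absolute constant $c>0$ such that $(\ast)$ is false whenever $3\le d-k\le cd$.
\end{corollary*}

Indeed, for $3\le m\le d^{1/5}$ we have $\Delta(d,m)\ge\Delta(d,3)=d^{-3/4+o(1)}$, and for larger $m$ we use Theorem \ref{t:large} with $\alpha=\frac15$. By monotonicity the two theorems also give $\Delta(d,m)=\sqrt m\,d^{-m/(2m-2)+o(1)}$, uniformly for $3\le m\le d$.

For flats of small dimension the depth is more informative than the defect, and here $(\ast)$ is not far from the truth.

\begin{theorem}\label{t:small}
There is an absolute constant $c>0$ such that for all $0\le k<d$, with $t=\frac{k+1}{d+1}$,
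\[\frac{c\,t}{\log(2/t)}\le\rho(d,k)\le t.\]
\end{theorem}

\subsubsection*{Remarks}
In codimension three the optimal depth is $\frac12-d^{-3/4+o(1)}$, whereas $(\ast)$ predicts $\frac12-\frac1{2d-2}$. For $k=\lfloor d/2\rfloor$, Theorem \ref{t:small} gives a depth bounded away from zero, where the bound of \cite{MP} is of order $1/d$.

The conjecture was originally stated for sets of $n$ points, with an additive error $O(1)$. By the Vapnik--Chervonenkis theorem, large random samples from our measures are counterexamples in that form, even with an error $o(n)$.

Our counterexamples need $d$ to be large. They do not decide $(\ast)$ for lines, and we do not know whether the logarithm in Theorem \ref{t:small} is necessary.

\section{Proof of Theorem \ref{t:fixed}}

In proving that deep flats exist we may restrict ourselves to any weakly dense class of measures. For suppose that $\mu_j\to\mu$ weakly and that $\mu_j$ has a $k$-flat of depth at least $\rho>0$. By tightness a subsequence of these flats converges, and by the portmanteau theorem the limit has depth at least $\rho$ for $\mu$. In this section $\mu$ is absolutely continuous.

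We begin by linearizing the problem. Let $\V$ be the Stiefel manifold of $d\times m$ matrices with orthonormal columns. Every flat of codimension $m$ has the form $\{x:V^Tx=z\}$ with $V\in\V$ and $z\in\R^m$. If $\nu$ is the image of $\mu$ under $x\mapsto V^Tx-z$, then the depth of this flat is $\frac12(1-I(\nu))$, where
\[I(\nu)=\sup_{u\in\R^m}\Big|\int\sgn\ip ua\,d\nu(a)\Big|\]
is the {\em imbalance} of $\nu$. Constants in this section may depend on $m$.

\subsubsection*{Finding a deep flat}
We take $z=0$ and put
\[g_V(u)=\int\sgn\ip{Vu}{x}\,d\mu(x),\qquad u\ne0.\]
This function is continuous in $(V,u)$, odd in $V$ and in $u$, and unchanged by positive scaling of $u$. So the imbalance is the maximum of $|g_V|$ over the $m$ facets $\{u_i=1\}$ of the cube $[-1,1]^m$. Fix $0<\gamma<\frac1{10}$, and allow the constants to depend on $\gamma$, but not on $d$ or $\mu$.

\begin{lemma}\label{l:test}
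Let $Q$ be one of these facets and let $0<\beta<c$. There is a continuous odd map $\Psi:\V\to\R^q$, with $q\le\beta^{-(1+6\gamma)(2m-2)/m}$, such that
\[\Psi(V)=0\implies\max_Q|g_V|\le C\beta.\]
\end{lemma}

This gives the upper bound in Theorem \ref{t:fixed}. Choose $\beta$ so that the bound on $q$ equals $(d-m)/m$. As $\V$ is $(d-m-1)$-connected, there is a continuous odd map $S^{d-m}\to\V$ \cite[Proposition 5.3.2]{MatBU}. By the Borsuk--Ulam theorem, the $m$ maps given by the lemma have a common zero. Hence $\Delta(d,m)\le C\beta$, and we let $\gamma\to0$.

The idea behind the lemma is to search continuously for points where $|g_V|$ is almost maximal, and to record the values of $g_V$ there. A continuous search has to branch whenever it meets a tie. We keep the number of ties bounded by random tie-breaking, which is possible because the search can be predicted from a small combinatorial model of $g_V$.

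\begin{proof}
Put $r=m-1$ and identify $Q$ with $[-1,1]^r$.

\smallskip
{\em Step 1: Models.} A {\em model of size $s$} is a function $\frac1s\sum_{j=1}^s\sgn f_j$ on $Q$, where the $f_j$ are affine. The hemispheres of $S^{m-1}$ have primal shatter function $O(n^{m-1})$. By the theorem of Matou\v{s}ek \cite{Mat95} (see also \cite{MWW}), every measure on the sphere can therefore be approximated within $\eta$ on all closed hemispheres by the uniform measure on $O(\eta^{-(2m-2)/m})$ points. Consequently, for every $V$ and every $0<\eta\le\frac12$, the function $g_V$ is uniformly within $\eta$ of a model of size at most
\[s(\eta)=\lceil C\eta^{-(2m-2)/m}\rceil.\]

For a bounded function $g$ on $Q$, an index $1\le i\le r$, and $y\in[-1,1]^{i-1}$, the {\em profile} of $g$ at $y$ is the function
\[h(x)=\sup\{|g(y,x,y')|:y'\in[-1,1]^{r-i}\},\qquad x\in[-1,1].\]
The profiles of a model are step functions, where a step may be a single point. The sequence of successive values of a step function on an interval will be called a {\em word}. The {\em dictionary} of a model is the set of words of all its profiles on all closed intervals.

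We claim that for models of size at most $s$, where $s\ge2$, each word has length $s^{O(1)}$, each dictionary has $s^{O(1)}$ words, and there are only $s^{O(s)}$ dictionaries. To see this, start with the $f_j$ and the functions $x_i\pm1$, and eliminate the variables one at a time, beginning with the last. From a family of functions $a_jx_i+b_j(x_1,\dots,x_{i-1})$ we pass to the family of all $a_j$, $b_j$, and $a_jb_l-a_lb_j$. The sign vector of the new family at a point determines the sequence of sign vectors of the old family along the line above that point. After $r$ rounds we are left with $s^{O(1)}$ numbers, each a polynomial of bounded degree in the at most $ms$ coefficients of the model. Their signs determine the cells of the resulting cylindrical decomposition, their order, and the signs of the $f_j$ on them. There are $s^{O(1)}$ cells, and these data determine the dictionary. By Warren's bound, in the form given in \cite{PR}, the number of possible sign vectors is $s^{O(s)}$. This proves the claim.

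\smallskip
{\em Step 2: Measuring intervals.} The profiles of $g_V$ may oscillate on arbitrarily small scales, so we measure intervals by $p$-variation and not by length. For $p\ge1$ and an interval $J$, let
\[[h]_{p,J}=\sup\Big(\sum_j|h(x_j)-h(x_{j-1})|^p\Big)^{1/p},\]
where the supremum is over finite increasing sequences in $J$. We omit $J$ when it is $[-1,1]$. This is a seminorm, its $p$-th power is superadditive in $J$, and
\begin{equation}\label{e:interp}
[h]_p^p\le(2\sup|h|)^{p-p'}[h]_{p'}^{p'}\qquad\text{for }p>p'.
\end{equation}

Let $h$ be a profile of $g_V$. By Step 1 there is a constant $A$ such that, for every $\eta\le\frac12$, the function $h$ is within $\eta$ of a step function with at most $\eta^{-A}$ steps. So along any increasing sequence at most $\eta^{-A}$ increments of $h$ exceed $2\eta$. Summing over dyadic $\eta$ gives $[h]_{A+1}^{A+1}\le B_0$ for a constant $B_0\ge1$.

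From now on we fix
\[\eta=\beta^{1+5\gamma},\qquad s=s(\eta),\qquad\tau=\beta^{1+2\gamma},\qquad K=\lceil\beta^{-\gamma}\rceil.\]
If $h^*$ is the corresponding profile of a model of size at most $s$ within $\eta$ of $g_V$, then $[h^*]_{A+1}^{A+1}\le\eta^{-A}$, and \eqref{e:interp} gives $[h-h^*]_p^p\le C\eta^{p-2A-1}$. We fix the constant $p>A+1$ so large that this implies
\begin{equation}\label{e:close}
[h-h^*]_p\le C\beta^{1+4\gamma}.
\end{equation}
Since $0\le h\le1$, we also have $[h]_p^p\le B_0$. Moreover, $[h]_{p,J}$ is continuous in $V$, $y$, and the endpoints of $J$. This follows from \eqref{e:interp} with $p'=A+1$, after parametrizing $J$ affinely by $[0,1]$.

\smallskip
{\em Step 3: The search.} Put $B_\ell=B_0(4/K)^\ell$, and let $\ell_*$ be the least $\ell$ with $B_\ell\le\beta^p$. Note that $\ell_*$ is bounded independently of $\beta$. Given a {\em seed} $\xi\in[0,\beta]^{K+1}$, we build a rooted tree with weights on its edges. Each inner node carries a triple $(y,J,\ell)$ such that $[h]_{p,J}^p\le B_\ell$, where $h$ is the profile of $g_V$ at $y$. Its {\em value} is $\max_Jh$. The root carries $(\emptyset,[-1,1],0)$.

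Suppose that $\ell<\ell_*$ and $J=[a,b]$. For $x\in J$ and $j=0,\dots,K$ define
\[t(x)=\frac K{B_\ell}[h]_{p,[a,x]}^p+\eta(x-a),\qquad
\sigma_j=\max_{x\in J}\big(h(x)-\beta|t(x)-j|\big).\]
The function $t$ is continuous and strictly increasing, with $t(a)=0$ and $t(b)\le K+\frac12$. Let $J_j=\{x\in J:|t(x)-j|\le2\}$, or $J_j=\{b\}$ if this set is empty. By superadditivity $[h]^p_{p,J_j}\le B_{\ell+1}$. The node gets the $K+1$ children $(y,J_j,\ell+1)$, and the edge to the $j$-th child gets the weight
\[\max\big\{0,\ \sigma_j+\xi_j+\tau-\max_i(\sigma_i+\xi_i)\big\}.\]
At least one of these weights is positive. Since $\max_i\sigma_i\ge\max_Jh-\beta/2$ and $\tau\le\beta/2$, a positive weight implies $\sigma_j>\max_Jh-2\beta$. The maximum defining $\sigma_j$ is then attained in $J_j$. Thus the value drops by at most $2\beta$ along an edge of positive weight.

If $\ell=\ell_*$, we append the left endpoint of $J$ to $y$, obtaining $y'$. The node gets a single child, joined to it with weight $1$. This child is a leaf of value $|g_V(y')|$ if $y'$ has $r$ coordinates, and otherwise it carries $(y',[-1,1],0)$. Here the value drops by at most $[h]_{p,J}\le\beta$.

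The shape of the tree does not depend on $V$. Its intervals, points, and weights depend continuously on $V$, and they are the same for $V$ and $-V$. Define $\Psi_\xi(V)$ to be the vector indexed by the leaves whose entry at a leaf with point $y'$ is $g_V(y')$ times the product of the weights on the path to that leaf. Then $\Psi_\xi$ is continuous and odd. Following edges of positive weight, we see that
\begin{equation}\label{e:nonzero}
\max_Q|g_V|>r(2\ell_*+1)\beta\implies\Psi_\xi(V)\ne0.
\end{equation}

\smallskip
{\em Step 4: Few ties.} Consider a model of size at most $s$ within $\eta$ of $g_V$, and a node $(y,J,\ell)$ with $\ell<\ell_*$. Define $t^*$ and $\sigma_j^*$ as above, using the profile $h^*$ of the model and omitting the term $\eta(x-a)$. Then $\sigma^*$ depends only on $\ell$ and on the word of $h^*$ on $J$. Since $B_\ell^{1/p}>\beta$, it follows from \eqref{e:close} that
\[\frac1{B_\ell}\Big|[h]^p_{p,[a,x]}-[h^*]^p_{p,[a,x]}\Big|\le p\,2^{p-1}\frac{[h-h^*]_p}{\beta}\le C\beta^{4\gamma}.\]
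Hence $|t-t^*|\le C\beta^{3\gamma}$, and $|\sigma_j-\sigma_j^*|\le C\beta^{1+3\gamma}\le\tau$. So if the $j$-th edge has positive weight, then
\begin{equation}\label{e:tie}
\sigma_j^*+\xi_j\ge\max_i(\sigma_i^*+\xi_i)-3\tau.
\end{equation}

For fixed $\sigma^*$ and a uniformly random seed, the probability that more than $T$ indices satisfy \eqref{e:tie} is at most
\[(K+1)^{T+1}(6\tau/\beta)^T=O_T(\beta^{\gamma(T-1)}).\]
Call a seed {\em good} for a dictionary if at most $T$ indices satisfy \eqref{e:tie}, for each word of the dictionary and each $\ell<\ell_*$. A dictionary has $\beta^{-O(1)}$ words, so for a suitable constant $T$ a random seed is good for it with probability at least $\frac12$. There are $s^{O(s)}$ dictionaries. By the union bound there is a set $\Xi$ of $O(s\log s)$ seeds which contains a good seed for each of them.

It follows that for every $V$ there is a $\xi\in\Xi$ such that $\Psi_\xi(V)$ has at most $T'=T^{r\ell_*}=O(1)$ nonzero entries. Let $L$ be a linear map to $\R^{T'}$ whose kernel contains no nonzero vector with at most $T'$ nonzero entries, for instance a Vandermonde matrix. By \eqref{e:nonzero}, the map $\Psi=(L\Psi_\xi)_{\xi\in\Xi}$ has the required property. It has $O(s\log s)$ coordinates, which is within the stated bound for small $\beta$.
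\end{proof}

\subsubsection*{A measure without deep flats}
Let $N\ge d$, and let $X$ be a Gaussian $N\times d$ matrix with rows $x_1,\dots,x_N$. Define $\mu_X$ to be the average of the uniform measures on the balls of radius $N^{-3}$ around the $x_i$.

Suppose that $\|X\|\le3\sqrt N$. Then for any unit vector $v$ at most $N/4$ of the rows satisfy $\ip v{x_i}\ge6$. So flats with $|z|\ge7$ have depth at most $\frac14$, and we only need to consider $|z|\le7$.

We will show that every projection leaves most of the directions well separated. This forces an imbalance, by the following variant of Alexander's lower bound for the discrepancy of halfspaces \cite{Ale}.

\begin{lemma}\label{l:sep}
Let $0<\delta<1$, and let $b_1,\dots,b_M\in S^{m-1}$ satisfy $|b_i\pm b_j|\ge\delta$ for $i\ne j$. Suppose that a measure $\nu$ on $\R^m\setminus\{0\}$ gives mass at least $\frac34$ to the vectors $a$ with $\min_i|\hat a-b_i|\le c\delta$. Then $I(\nu)\ge c\sqrt{\delta/M}$.
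\end{lemma}

\begin{proof}
Expand $\sgn=\sum_j\alpha_jH_j$ in orthonormal Hermite polynomials. Recall that for unit vectors $a,b$ and a Gaussian vector $G$, the expectation of $H_j(\ip Ga)H_l(\ip Gb)$ is $\ip ab^j$ if $j=l$ and zero otherwise. As $\sum\alpha_j^2t^j=\frac2\pi\arcsin t$, we have $\alpha_j^2\ge cj^{-3/2}$ for odd $j$. Let $D=\lceil C_0\delta^{-2}\rceil$ for a large constant $C_0$, and put
\[P(t)=\sum_{j=D}^{2D}\alpha_j^2t^j,\qquad F=\sum_{i=1}^M\sum_{j=D}^{2D}\alpha_jH_j(\ip G{b_i}).\]
Then $P(1)\ge c\delta$, and
\[w(a):=\E\big[F\sgn\ip Ga\big]=\sum_iP(\ip{\hat a}{b_i}),\qquad\E F^2=\sum_iw(b_i).\]

Fix $a$ and let $d_i=\min|\hat a\pm b_i|$, so that $|P(\ip{\hat a}{b_i})|\le P(1)e^{-Dd_i^2/2}$. At most one index has $d_i<\delta/2$, and by comparing volumes at most $(l+2)^m$ indices have $d_i<(l+1)\delta/2$. The indices with $d_i\ge\delta/2$ therefore contribute at most
\[P(1)\sum_{l\ge1}(l+2)^me^{-C_0l^2/8}\le0.1\,P(1)\]
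in absolute value. Thus $|w|\le1.1\,P(1)$ everywhere. If $|\hat a-b_i|\le0.1/\sqrt D$, then the $i$-th term is at least $P(1)\ip{\hat a}{b_i}^{2D}\ge0.9\,P(1)$, so $w(a)\ge0.8\,P(1)$. We conclude that
\[0.3\,P(1)\le\int w\,d\nu\le I(\nu)\,\E|F|\le I(\nu)\sqrt{1.1\,MP(1)}.\qedhere\]
\end{proof}

Now take $N=\lceil Ld\log d\rceil$ and $\delta=\lambda N^{-1/(m-1)}$, where $L$ is a large and $\lambda$ a small constant. For fixed $V$ and $|z|\le7$, the vectors $a_i=V^Tx_i-z$ are independent, and both $a_i$ and $\hat a_i$ have bounded densities. Call $i$ {\em bad} if $|a_i|<\lambda$ or if $\min|\hat a_i\pm\hat a_j|<\delta$ for some $j<i$. Given $a_1,\dots,a_{i-1}$, this has probability at most $C\lambda^{m-1}\le2^{-8}$. So the probability that at least $N/4$ indices are bad is at most $2^N2^{-2N}=2^{-N}$.

Choose $N^{-3}$-nets for $V$, in the operator norm, and for $z$. They give at most $(21N^3)^{m(d+1)}\le2^{N/2}$ pairs. For large $d$ we may thus fix an $X$ with $\|X\|\le3\sqrt N$ such that each of these pairs has fewer than $N/4$ bad indices.

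Given any $V$ and $|z|\le7$, let the $a_i$ be those of a nearest pair from the nets. The map $x\mapsto V^Tx-z$ sends the ball around $x_i$ to within $N^{-2}$ of $a_i$. If $i$ is not bad, the directions of the image points are within $2N^{-2}/\lambda\le c\delta$ of $\hat a_i$. Applying Lemma \ref{l:sep} to these $\hat a_i$ gives
\[\Delta(d,m)\ge c\sqrt{\delta/N}\ge c\,(d\log d)^{-\frac m{2m-2}},\]
which completes the proof of Theorem \ref{t:fixed}.\qed

\section{Proof of Theorem \ref{t:large}}\label{s:large}

From now on the constants do not depend on $m$.

\subsubsection*{Finding a deep flat}
We normalize the measure and then project at random, a strategy also used by Klartag \cite{Kla}. Put $n=d+1$. We may assume that the measure is uniform on $N\ge n$ points $p_i$ in general position. Lift them to $x_i=(p_i,1)\in\R^n$, and let $\mu$ now denote the uniform measure on the $x_i$. It suffices to find an $m$-dimensional subspace $U\subset\R^n$ such that
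\begin{equation}\label{e:lin}
\mu\{x:\ip ux>0\}\ge\rho\qquad\text{for all }u\in U\setminus\{0\}.
\end{equation}
Indeed, if $\rho>0$, then $U$ does not contain $(0,\dots,0,-1)$, so $U^\perp$ meets $\R^d\times\{1\}$ in a $(d-m)$-flat, and this flat has depth at least $\rho$.

The existence of $U$ is not affected by invertible linear maps or by positive scaling of the $x_i$. Any $n$ of the $x_i$ are linearly independent, so by Forster's theorem \cite{For} we can use these operations to arrange that
\begin{equation}\label{e:iso}
|x_i|=1\quad\text{for all }i,\qquad n\int xx^T\,d\mu(x)=\mathrm{Id}.
\end{equation}

The geometric Brascamp--Lieb inequality \cite{Bar,BCCT} states that if linear maps $B_i$ and numbers $c_i>0$ satisfy $B_iB_i^T=\mathrm{Id}$ and $\sum c_iB_i^TB_i=\mathrm{Id}$, then $\int\prod(f_i\circ B_i)^{c_i}\le\prod(\int f_i)^{c_i}$ for all nonnegative $f_i$. Multiplying each $f_i$ by the Gaussian density shows that the same holds for Gaussian integrals. Let $\Gamma$ be a Gaussian $n\times m$ matrix and $G$ a Gaussian vector in $\R^m$. Taking $B_i\Gamma=\Gamma^Tx_i$ and $c_i=n/N$, we obtain, for every bounded function $\varphi$,
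\begin{equation}\label{e:BL}
\E\exp\Big(n\int\varphi(\Gamma^Tx)\,d\mu(x)\Big)\le\big(\E e^{\varphi(G)}\big)^n.
\end{equation}

Let $\varepsilon=\sqrt{m/n}$, which we may assume is at most $\frac12$. Define $\psi(t)=\min\{1,\max\{0,t/\varepsilon\}\}$ and
\[Y(v)=\int\psi(\ip{\Gamma v}x)\,d\mu(x)-\E\psi(Z),\qquad v\in S^{m-1}.\]
Since $\E\psi(Z)\ge\frac12-\varepsilon$, it is enough to prove that $\E\sup|Y|\le C\varepsilon$. We can then take $U$ to be the column space of a suitable $\Gamma$.

For unit vectors $v,v'$, the function $\varphi(G)=\psi(\ip vG)-\psi(\ip{v'}G)$ has mean zero and satisfies $|\varphi|\le1$ and $\E\varphi^2\le|v-v'|$. To check the last bound we may assume $|v-v'|\le1$. Write the two inner products as $aZ_1\pm bZ_2$, with independent standard normal $Z_1,Z_2$, where $b=|v-v'|/2$ and $a^2+b^2=1$. A given number lies between them with probability at most $2b/(\pi a)\le|v-v'|$, and $\psi$ is an average of indicators of half-lines.

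Let $J$ be maximal with $2^{-J}\ge\varepsilon^2$. For $1\le j\le J$, let $v_j$ be a nearest point to $v$ in a $2^{-j}$-net of $S^{m-1}$ of size at most $(3\cdot2^j)^m$. Set $Y(v_0)=0$. For each $j$ there are at most $e^{Cjm}$ differences $Y(v_j)-Y(v_{j-1})$, and each comes from a function $\varphi$ of mean zero with $|\varphi|\le1$ and $\E\varphi^2\le3\cdot2^{-j}$. With $\lambda_j=\varepsilon2^{j/2}\le1$ we have $\E e^{\pm\lambda_j\varphi}\le e^{3\varepsilon^2}$. By \eqref{e:BL} and Jensen's inequality,
\[\E\max_v|Y(v_j)-Y(v_{j-1})|\le\frac{Cjm+3\varepsilon^2n}{\lambda_jn}\le Cj2^{-j/2}\varepsilon.\]
These bounds sum to at most $C\varepsilon$. Finally, \eqref{e:iso} gives
\[|Y(v)-Y(v_J)|\le\frac{|\Gamma(v-v_J)|}{\varepsilon\sqrt n}\le\frac{2\varepsilon\|\Gamma\|}{\sqrt n},\]
and the right side has expectation at most $4\varepsilon$. This proves that $\Delta(d,m)\le C\sqrt{m/d}$.

\subsubsection*{A measure without deep flats}
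We use $\mu_X$ again, this time with $N$ proportional to $d$. Lemma \ref{l:sep} does not see the factor $\sqrt m$. In its place we show that Gaussian vectors have an imbalance which survives even if each of them is moved by a fixed fraction of its length.

\begin{lemma}\label{l:robust}
For every $\alpha>0$ there are $\theta,c>0$ with the following property. Let $N$ be large and let $m$ be even, with $N^\alpha\le m\le cN$. Then there is a set $\mathcal S\subset(\R^m)^N$ of Gaussian measure at least $1/N$ such that for all $(a_1,\dots,a_N)\in\mathcal S$ and all measures $\nu_1,\dots,\nu_N$ on $\R^m\setminus\{0\}$,
\[\frac1N\sum_i\int|a-a_i|\,d\nu_i(a)\le\theta\sqrt m\implies I\Big(\frac1N\sum_i\nu_i\Big)\ge c\sqrt{\frac mN}.\]
\end{lemma}

\begin{proof}
Put $p=m/2$, $D=\lceil4/\alpha\rceil$, and $\Phi(t)=\E\sgn(t+Z)$. The even function $\Phi'(t/\sqrt2)$ is not a polynomial. So by the Hahn--Banach theorem there is an even function $H$ with $|H|\le\frac12$, orthogonal in Gaussian $L^2$ to all polynomials of degree less than $D$, such that
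\[\kappa:=\E\big[H(Z)\Phi'(Z/\sqrt2)\big]>0.\]

Let $a_i=(b_i,e_i)\in\R^p\times\R^p$ be independent Gaussian vectors. With probability at least $\frac12$ we have $\big||b_i|/\sqrt p-1\big|\le p^{-1/3}$ and $|\ip{\hat b_i}{\hat b_j}|\le p^{-1/3}$ for all $i\ne j$. Fix such vectors $b_i$, and let $W$ be the Gaussian $N\times p$ matrix with rows $e_i$.

Let $G,G',G''$ be further independent Gaussian vectors in $\R^p$, and define $f\in\R^N$ by $f_i=H(\ip G{\hat b_i})/\sqrt N$. Then $|f|\le\frac12$, and the Hermite expansion of $H$ shows that $|\E f_if_j|\le p^{-D/3}/(4N)\le1/(4N^2)$ for $i\ne j$. Therefore
\begin{equation}\label{e:gram}
\E\ip f\zeta^2\le|\zeta|^2/N\qquad\text{for all }\zeta\in\R^N.
\end{equation}
For a given $W$ consider the random direction
\[u=\big(G+G',\ W^Tf+\sqrt{1-|f|^2}\,G''\big),\]
and put $w_W(a)=\E_u\sgn\ip ua$. Clearly $I(\nu)\ge\int w_W\,d\nu$ for every $\nu$. We show that $w_W$ is large at the $a_i$ and varies slowly.

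\smallskip
Given $G$ and $e_i$, and with the other rows of $W$ random, $\ip u{a_i}$ is normal with mean $\ip G{b_i}+f_i|e_i|^2$ and variance $\sigma^2=|b_i|^2+(1-f_i^2)|e_i|^2$. By Taylor's formula,
\[\E w_W(a_i)=\E\,\Phi\Big(\frac{\ip G{b_i}}\sigma\Big)+\E\Big[\Phi'\Big(\frac{\ip G{b_i}}\sigma\Big)\frac{f_i|e_i|^2}\sigma\Big]+O\Big(\frac pN\Big).\]
The first term vanishes, because $\Phi$ is odd and $\sigma$ is even in $G$. The second is $(\kappa/\sqrt2+o(1))\sqrt{p/N}$ as $N\to\infty$, because $|b_i|/\sigma$ and $|e_i|^2/(\sigma\sqrt p)$ both tend to $1/\sqrt2$ in $L^2$. So if $m/N$ is small enough, then
\begin{equation}\label{e:planted}
\E w_W(a_i)\ge\tfrac\kappa2\sqrt{p/N}.
\end{equation}

For a fixed unit vector $a=(b,e)$ we have $w_W(a)=\E_G\Phi(\ell_a)$, where
\[\ell_a=\frac{\ip Gb+\ip f{We}}{s_a},\qquad s_a=\sqrt{1-|f|^2|e|^2}\ge\frac{\sqrt3}2.\]
Let $\Omega$ be the convex set $\{\|W\|\le3\sqrt N\}$. For $W\in\Omega$ and unit vectors $a,a'$, inequality \eqref{e:gram} gives $\E_G(\ell_a-\ell_{a'})^2\le C|a-a'|^2$. The gradient of $w_W(a)$ with respect to $W$ is $\E_G[\Phi'(\ell_a)s_a^{-1}fe^T]$. By \eqref{e:gram} and duality, $|\E_G[f\varphi^T]|^2\le\E_G|\varphi|^2/N$ for any vector-valued function $\varphi$ of $G$. As $\Phi'$ is bounded and Lipschitz, the function $W\mapsto w_W(a)-w_W(a')$ has Lipschitz constant at most $C|a-a'|/\sqrt N$ on $\Omega$.

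Let $\tilde w=w_{\tilde W}$, where $\tilde W$ is the point of $\Omega$ nearest to $W$. Then $\tilde w(a)-\tilde w(a')$ obeys the same Lipschitz bound for all $W$. It has mean zero, since the substitution $G\mapsto-G$ shows that it is odd in $W$. By Gaussian concentration and Dudley's inequality, for $0<\delta\le2$,
\[\E\sup_{|a-a'|\le\delta}|\tilde w(a)-\tilde w(a')|\le\frac C{\sqrt N}\int_0^\delta\sqrt{m\log(5/t)}\,dt\le C\delta^{3/4}\sqrt{\frac pN}.\]
Let $\Lambda$ be the supremum of $|\tilde w(a)-\tilde w(a')|/|a-a'|^{1/2}$ over distinct unit vectors. Summing over dyadic $\delta$ gives $\E\Lambda\le C\sqrt{p/N}$.

\smallskip
Now $\tilde w=w_W$ except with probability $e^{-N/2}$. So by \eqref{e:planted} there is a constant $\vartheta>0$, depending only on $\kappa$, such that
\[R=\frac1N\sum_i\tilde w(a_i)-\vartheta\Lambda\]
has expectation at least $\frac\kappa4\sqrt{p/N}$. As $R\le1$, we have $R\ge\frac\kappa8\sqrt{p/N}$ with probability at least $\frac\kappa8\sqrt{p/N}$. Let $\mathcal S$ be the event that this inequality holds, that $W\in\Omega$, and that the $b_i$ are as above. Its probability is at least $1/N$.

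On $\mathcal S$ we have $|\hat a-\hat a_i|\le2|a-a_i|/|a_i|\le6|a-a_i|/\sqrt m$. Take $\theta=\vartheta^2/6$. If the $\nu_i$ satisfy the hypothesis, then the average of $|\hat a-\hat a_i|^{1/2}$ is at most $\vartheta$ by Jensen's inequality, and so $\frac1N\sum_i\int w_W\,d\nu_i\ge R$.
\end{proof}

To finish the proof of Theorem \ref{t:large} we may assume, by monotonicity, that $m$ is even and $m\ge d^\alpha-1$. We apply Lemma \ref{l:robust} with $\alpha/2$ in place of $\alpha$ and with $N=Ld$, where $L$ is a large integer constant. Put $\delta=\theta/6$.

For fixed $V\in\V$ the matrix $XV$ is Gaussian. Its distance from $\mathcal S$ is a $1$-Lipschitz function whose median is at most $\sqrt{2\log N}$. So this distance is less than $2\delta\sqrt{mN}$, except with probability $e^{-\delta^2mN/2}$. The manifold $\V$ has a $\delta$-net in the operator norm of size at most $(3/\delta)^{md}$. If $L\ge4\delta^{-2}\log(3/\delta)$, we may therefore fix an $X$ with $\|X\|\le3\sqrt N$ for which the distance bound holds throughout the net. Since $|XV-XV'|\le\sqrt m\,\|X\|\,\|V-V'\|$, every $XV$ is then within $5\delta\sqrt{mN}$ of some $(a_1,\dots,a_N)\in\mathcal S$.

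For $|z|\le7$, let $\nu_i$ be the image under $x\mapsto V^Tx-z$ of the uniform measure on the ball around $x_i$. Then
\[\frac1N\sum_i\int|a-a_i|\,d\nu_i(a)\le5\delta\sqrt m+8\le\theta\sqrt m.\]
By Lemma \ref{l:robust}, every flat of codimension $m$ has depth at most $\frac12-c\sqrt{m/(Ld)}$ with respect to $\mu_X$.\qed

\section{Proof of Theorem \ref{t:small}}

For the upper bound, take the uniform measure on the vertices of a simplex. After projecting along a given $k$-flat, so that the flat becomes the origin of $\R^{d-k}$, some $d-k$ of the vertices are linearly independent. They lie in an open halfspace bounded by a hyperplane through the origin, so the flat has depth at most $\frac{k+1}{d+1}$.

For the lower bound we may assume $k\ge1$, by Rado's theorem. We return to the setting of \eqref{e:lin} and \eqref{e:iso}, and adapt the Gaussian proof of the Garnaev--Gluskin theorem \cite{GG}. For a unit vector $u\in\R^n$ let $y_u(x)=\sqrt n\ip ux$, so that $\int y_u^2\,d\mu=1$. For $0<\theta<1$ let
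\[T=\Big\{u\in S^{n-1}:\int|y_u|\,d\mu\le\theta\Big\}.\]
If $u\in T$, $s>0$, and $G$ is a Gaussian vector in $\R^n$, then \eqref{e:iso} gives
\[\ip Gu=\sqrt n\int\ip Gx\,y_u(x)\,d\mu\le\sqrt n\Big(s\theta+\Big(\int(|\ip Gx|-s)_+^2\,d\mu\Big)^{1/2}\Big).\]
We have $\E(|Z|-s)_+^2\le e^{-s^2/2}$. Choosing $s=2\sqrt{\log(1/\theta)}$ and
\[\theta^2=\frac{ck}{n\log(2n/k)},\]
with $c$ sufficiently small, we obtain
\[\E\sup_{u\in T}\ip Gu\le\theta\sqrt n\,\big(1+2\sqrt{\log(1/\theta)}\big)<\sqrt{k/2}.\]

Gordon's inequality \cite{Gor} states that for a Gaussian $k\times n$ matrix $A$ and a nonempty closed set $T\subset S^{n-1}$,
\[\E\min_{u\in T}|Au|\ge\frac k{\sqrt{k+1}}-\E\max_{u\in T}\ip Gu.\]
Hence some subspace of codimension $k$ misses $T$. Inside it choose a subspace $U$ of dimension $n-k-1=d-k$ on which the linear functional $u\mapsto\int\ip ux\,d\mu$ vanishes. For every unit vector $u\in U$, the Cauchy--Schwarz inequality gives
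\[\frac\theta2<\frac12\int|y_u|\,d\mu=\int(y_u)_+\,d\mu\le\sqrt{\mu\{y_u>0\}}.\]
Thus \eqref{e:lin} holds with $\rho=\theta^2/4$.\qed

\end{document}
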